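# Embedding all pro-p Iwahori–Hecke modules into smooth representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ollivier and Schneider proved that, under a splitting hypothesis (sur), a torsionfree class of pro-p Iwahori–Hecke modules embeds fully faithfully into the smooth representations of a split reductive group. Over a local function field we remove both the hypothesis and the restriction to the torsionfree class, for every split group and every p. In particular, in characteristic p every simple Hecke module is the space of invariants of an irreducible admissible representation. We also show that the restriction on the field cannot be dropped. For p ≥ 5, (sur) fails over every unramified extension of ℚ_p as soon as the group has a simple factor of rank at least two.

## 1. Introduction

Let $F$ be a nonarchimedean local field with ring of integers $\mathcal O$, uniformizer $\pi$ and residue field $\mathbb F_q$ of characteristic $p$. Let $\mathbf G$ be a split connected reductive group, $G=\mathbf G(F)$, and $I$ a pro-$p$ Iwahori subgroup. For a commutative ring $k$ put
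$$X=k[G/I],\qquad H=\operatorname{End}_G(X)^{\rm op}=X^I,\qquad X^*=\operatorname{Hom}_H(X,H).$$
Let $\operatorname{Mod}^I(G)$ be the category of smooth $k$-representations generated by their $I$-invariants. For a left $H$-module $M$, Ollivier and Schneider [OS] define
$$\mathfrak t(M)=\operatorname{im}\big(X\otimes_HM\to\operatorname{Hom}_H(X^*,M)\big).$$
They also define a torsionfree class $\mathcal F_G\subseteq\operatorname{Mod}(H)$ and consider the hypothesis

**(sur)** $H$ is a direct summand of the right $H$-module $X$.

Their main theorem [OS, Thm. 1.9, Cor. 1.10] says that if $k$ is a field and (sur) holds, then $\mathfrak t(M)^I=M$ for $M\in\mathcal F_G$, and $\mathfrak t$ is fully faithful on $\mathcal F_G$.

### Previously known results

The difficult case is that of a field $k$ of characteristic $p$. The best results I know in this case are the following.

* Hypothesis (sur) holds for $SL_2$, $PGL_2$ and $GL_2$ [OS, Cor. 2.7]. For $SL_2(F)$ with $F\ne\mathbb Q_p$, $p\neq2$ and $\mathbb F_q\subseteq k$, the class $\mathcal F_G$ contains no nonzero supersingular module [OS, §3.4].
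* The functor $V\mapsto V^I$ is an equivalence $\operatorname{Mod}^I(G)\simeq\operatorname{Mod}(H)$ for $GL_2(\mathbb Q_p)$ and $SL_2(\mathbb Q_p)$ [O1, Kz1, OS]. It is not an equivalence if $\mathbf G$ is not a torus, $p>7$ and $F\neq\mathbb Q_p$ (Kozioł [Kz2]).
* For general $G$ and algebraically closed $k$, Abe [A] embeds the finite-dimensional modules that correspond to successive extensions of subquotients of principal series.
* Dupré and Kohlhaase [DK] embed the Gorenstein projective modules. Kohlhaase [Ko] embeds all of $\operatorname{Mod}(H)$, but into coefficient systems on the building rather than into representations.
* Herzig, Kozioł and Vignéras [HKV] prove that irreducible admissible supercuspidal representations exist for all reductive groups when $\operatorname{char}F=0$. I know of no such result covering all split groups when $\operatorname{char}F=p$.

### New results

Suppose $\operatorname{char}F=p$. Then $F=\mathbb F_q((\pi))$, and we regard $\mathbf G$ as a group over $\mathbb F_q$. Let $\mathbf U,\mathbf U^-$ be opposite maximal unipotent subgroups, with $I$ the preimage of $\mathbf U(\mathbb F_q)$ in $\mathbf G(\mathcal O)$. Consider the discrete subgroup
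$$\Gamma=\{g\in\mathbf G(\mathbb F_q[\pi^{-1}]) : g \bmod \pi^{-1}\in\mathbf U^-(\mathbb F_q)\}.$$
For a $k$-module $E$, let $C^\infty(\Gamma\backslash G,E)$ be the smooth part of the space of functions $\Gamma\backslash G\to E$ under right translation.

**Theorem A.** *Let $\operatorname{char}F=p$. Let $\mathbf G$ be any split connected reductive group and $k$ any commutative ring.*

1. *The map $H=X^I\to X_\Gamma$ to the $\Gamma$-coinvariants is bijective. In particular, (sur) holds.*
2. *There is a fully faithful functor $\mathfrak s:\operatorname{Mod}(H)\to\operatorname{Mod}^I(G)$ with a natural isomorphism $M\cong\mathfrak s(M)^I$ for every $H$-module $M$. It preserves injections and surjections.*
3. *The essential image of $\mathfrak s$ consists of the $V\in\operatorname{Mod}^I(G)$ that embed in $C^\infty(\Gamma\backslash G,E)$ for some $E$.*
4. *If $k$ is a field of characteristic $p$, then $\mathfrak s\cong\mathfrak t$ on $\mathcal F_G$.*

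Thus the embedding of [OS] exists unconditionally and extends to the whole of $\operatorname{Mod}(H)$. This strengthens [OS] even for $SL_2$.

**Corollary B.** *Let $\operatorname{char}F=p$ and let $k$ be a field of characteristic $p$.*

1. *The map $V\mapsto V^I$ is a bijection, on isomorphism classes, from the irreducible smooth representations with a nonzero $\Gamma$-invariant linear form to the simple $H$-modules. All these representations are admissible.*
2. *If $k$ is algebraically closed, every simple supersingular $H$-module equals $V^I$ for an irreducible admissible supercuspidal representation $V$. In particular, such representations exist for every split $G$.*

In characteristic zero the situation is different.

**Theorem C.** *Let $p\ge5$, let $F/\mathbb Q_p$ be finite and unramified, and let $k$ be a field of characteristic $p$. Suppose that the root system of $\mathbf G$ has an irreducible component $\Phi_1$ of rank at least $2$.*

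1. *There is a simple $H$-module $N$ with $\mathfrak t(N)=0$. In particular, (sur) is false.*
2. *If $F=\mathbb Q_p$ and $\Phi_1$ is not of type $C_r$ (where $C_2=B_2$), one can choose $N$ with $X\otimes_HN=0$. Then $N$ does not embed in $V^I$ for any smooth representation $V$.*

For example, for $GL_n(\mathbb Q_p)$ with $n\ge3$ and $p\geq 5$, no functor $\mathfrak s$ satisfies $\mathfrak s(M)^I\cong M$ for all $M$. This paper does not decide (sur) in higher rank over ramified extensions of $\mathbb Q_p$, or over $p$-adic fields with $p\le3$.

Theorem A is an analogue for loop groups of the theory of Curtis, Richen and Cabanes for finite groups of Lie type (see [Ca] and [CE, Ch. 6]). The group $\Gamma$ plays the role of the opposite unipotent subgroup, and Lemma 3 adapts an argument from that theory. Lemma 1 is an integral form of the familiar Radon transform for bundles on $\mathbb P^1$; compare [BK].

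## 2. Notation and standard facts

In this section $F$ is arbitrary. Fix a split maximal torus $\mathbf T$ and Chevalley root homomorphisms $x_\alpha$. Put $K=\mathbf G(\mathcal O)$, and let $\mathcal B=\mathbf T(\mathcal O)I$ be the Iwahori subgroup.

Put $\widetilde W=N_G(\mathbf T)/(\mathbf T(F)\cap I)$. This is an extension of the extended affine Weyl group $W$ by $\mathbf T(\mathbb F_q)$. Let $\ell$ be its length function and $\widetilde\Omega$ the subgroup of elements of length zero.

An affine root $a=(\alpha,n)$ is positive if $n\geq1$, or if $n=0$ and $\alpha>0$. Write $x_a(c)=x_\alpha(c\pi^n)$. The simple affine roots are the $(\alpha,0)$ with $\alpha$ simple, and the $(-\theta,1)$ with $\theta$ the highest root of a component.

For a simple affine root $a$ there is a homomorphism $\varphi_a:SL_2(\mathcal O)\to G$ which restricts to $x_a$ and $x_{-a}$ on the upper and lower unipotent subgroups. Put
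$$n_a=\varphi_a\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad h_a(c)=\varphi_a\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix}.$$
Matrix multiplication gives
$$x_a(c)n_a=n_ax_{-a}(-c),\qquad x_a(c)n_a=x_{-a}(c^{-1})\,h_a(-c)\,x_a(-c^{-1})\quad(c\in\mathcal O^\times).\tag{2.1}$$
We have $\ell(wn_a)>\ell(w)$ if and only if $w(a)>0$. Likewise $\ell(n_aw)>\ell(w)$ if and only if $w^{-1}(a)>0$. The group $\widetilde\Omega$ normalizes $I$, and
$$In_aI=\bigsqcup_{c\in\mathbb F_q}x_a(c)n_aI.\tag{2.2}$$
Elements of $\mathbb F_q$ are always lifted to $\mathcal O$ by Teichmüller representatives.

We use the following facts from [V1]. The characteristic functions $\tau_w$ of $IwI$, for $w\in\widetilde W$, form a basis of $H$. Write $\tau_a=\tau_{n_a}$. The defining relations of $H$ are $\tau_w\tau_{w'}=\tau_{ww'}$ when lengths add, and
$$\tau_a^2=q\,\tau_{n_a^2}+\sum_{c\in\mathbb F_q^\times}\tau_{h_a(c)}\tau_a.\tag{2.3}$$
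The algebra $H$ is finite over a finitely generated central subalgebra. Hence, over a field, its simple modules are finite-dimensional.

Let $\delta\in X$ be the characteristic function of $I$; it corresponds to $1\in H$. The actions of $H$ on $X$ and on $V^I$ are
$$(g\delta)\tau_w=\sum_{h\in IwI/I}gh\delta,\qquad \tau_wv=\sum_{h\in IwI/I}hv.$$

## 3. Function fields

Throughout this section $F=\mathbb F_q((\pi))$. We identify $\widetilde W$ with the group of $\mathbb F_q[\pi^{\pm1}]$-points of the normalizer of $\mathbf T$. For $c\in\mathbb F_q$ we have $x_a(c)\in I$ if $a>0$, and $x_a(c)\in\Gamma$ if $a<0$. Also $w\,x_a(\mathbb F_q)\,w^{-1}=x_{w(a)}(\mathbb F_q)$.

### 3.1. The group $\Gamma$

Let $I^-\subset\mathbf G(\mathbb F_q((\pi^{-1})))$ be the pro-$p$ Iwahori subgroup attached to $\mathbf U^-$. Its affine roots are exactly the negative ones, and
$$\Gamma=I^-\cap\mathbf G(\mathbb F_q[\pi^{\pm1}]).$$
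Apply the facts of §2 to $I^-$. The group $\widetilde\Omega$ normalizes $I^-$, and by (2.1)
$$I^-n_aI^-=\bigsqcup_c I^-n_ax_{-a}(-c)=\bigsqcup_cI^-x_a(c)n_a.$$
Intersecting with $\mathbf G(\mathbb F_q[\pi^{\pm1}])$ gives:

**(3.1)** The group $\widetilde\Omega$ normalizes $\Gamma$. Right multiplication by any element of $\Gamma$ permutes the $q$ cosets $\Gamma x_a(c)n_a$, $c\in\mathbb F_q$.

The Birkhoff decomposition [HNY, Prop. 1.1(4)] states that
$$G=\bigsqcup_{w\in W}\mathbf T(\mathbb F_q)\Gamma\, w\,\mathcal B.$$
It refines to
$$G=\bigsqcup_{w\in\widetilde W}\Gamma wI.\tag{3.2}$$
Indeed, these sets cover $G$. Suppose that $\gamma w=w'i$ with $\gamma\in\Gamma$ and $i\in I$. Then $w'=wh$ with $h\in\mathbf T(\mathbb F_q)$, and $w^{-1}\gamma w=hi\in\mathcal B$. The group $\Gamma\cap w\mathcal Bw^{-1}$ is discrete and compact, hence finite. It lies in the pro-$p$ group $I^-$, so it is a $p$-group. Thus the image $h$ of $hi$ in $\mathcal B/I=\mathbf T(\mathbb F_q)$ has $p$-power order, and $h=1$.

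### 3.2. The retraction

**Lemma 1.** *The map of right $H$-modules $H=X^I\to X_\Gamma$ is bijective.*

*Proof.* By (3.2), the classes $[w]$ of the vectors $w\delta$, for $w\in\widetilde W$, form a basis of $X_\Gamma$. For $\omega\in\widetilde\Omega$ we have $[w]\tau_\omega=[w\omega]$. By (2.2), $[w]\tau_a$ is the class of $\sum_cwx_a(c)n_a\delta$.

If $w(a)<0$, then $wx_a(c)w^{-1}\in\Gamma$. If $w(a)>0$, then $wx_{-a}(c)w^{-1}\in\Gamma$, and we apply (2.1) to the terms with $c\neq0$. We obtain
$$[w]\tau_a=\begin{cases}q\,[wn_a]&\text{if }\ell(wn_a)<\ell(w),\\ [wn_a]+\sum_{c\ne0}[wh_a(c)]&\text{if }\ell(wn_a)>\ell(w).\end{cases}$$
By induction on length,
$$[1]\tau_w\in[w]+\sum_{\ell(w')<\ell(w)}k\,[w'].$$
So the map $h\mapsto[1]h$ is unitriangular, and hence bijective. ∎

Let $\lambda:X\to X_\Gamma\cong H$ be the resulting map. It is right $H$-linear, $\Gamma$-invariant, and the identity on $H$. This proves Theorem A(1).

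Let $\mathcal A\subset k[G]$ be the subalgebra generated by $\widetilde\Omega$ and the elements
$$T_a=\sum_{c\in\mathbb F_q}x_a(c)n_a\qquad(a\text{ a simple affine root}).$$
The formula $T\delta=\delta\,\tau(T)$ defines a surjective algebra homomorphism $\tau:\mathcal A\to H$, with $\tau(T_a)=\tau_a$ and $\tau(\omega)=\tau_\omega$.

For any representation $V$, an element $T\in\mathcal A$ acts on $V^I$ as $\tau(T)$. By (3.1), $T$ also preserves $\ker(V\to V_\Gamma)$. Hence $\mathcal A$ acts on $V_\Gamma$, and the map $V^I\to V_\Gamma$ is $\mathcal A$-linear.

**Lemma 2.** *For $T\in\mathcal A$ and $x\in X$ we have $\lambda(Tx)=\tau(T)\lambda(x)$.*

*Proof.* The vectors $x$ and $\lambda(x)\in X^I$ have the same class in $X_\Gamma$. Hence so do $Tx$ and $T\lambda(x)=\tau(T)\lambda(x)\in X^I$. ∎

### 3.3. The functor

We extend functions on $G$ linearly to $k[G]$. For an $H$-module $M$ define
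$$\mathfrak r(M)=\{f\in C^\infty(\Gamma\backslash G,M): f(Tg)=\tau(T)f(g)\text{ for all }T\in\mathcal A,\ g\in G\}.$$
This is a smooth representation of $G$ under right translation.

**Lemma 3.** *A function $f\in\mathfrak r(M)$ that vanishes on $I$ is zero.*

*Proof.* By (3.2) it suffices to show that $f$ vanishes on $wI$ for all $w\in\widetilde W$. We use induction on $\ell(w)$. If $\ell(w)=0$, then $f(wi)=\tau_wf(i)=0$.

Otherwise write $w=n_aw'$ with $\ell(w')=\ell(w)-1$. Then $w'^{-1}(a)>0$, so $x_a(\mathbb F_q)w'I=w'I$. Let $g\in w'I$. We use (2.1), together with $x_{-a}(\mathbb F_q)\subset\Gamma$ and $h_a(-c)\in\widetilde\Omega$, to obtain
$$\tau_af(g)=f(T_ag)=f(n_ag)+\sum_{c\ne0}\tau_{h_a(-c)}\,f\big(x_a(-c^{-1})g\big).$$
The points $g$ and $x_a(-c^{-1})g$ lie in $w'I$, where $f$ vanishes by induction. Hence $f(n_ag)=0$. ∎

**Proof of Theorem A(2).** By Lemma 2 there is a natural $G$-map
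$$X\otimes_HM\to\mathfrak r(M),\qquad x\otimes m\mapsto\big(g\mapsto\lambda(gx)m\big).\tag{3.3}$$
Define $\mathfrak s(M)$ to be its image. Let $f_m$ be the image of $\delta\otimes m$. The functions $f_m$ generate $\mathfrak s(M)$. The map $m\mapsto f_m$ from $M$ to $\mathfrak s(M)^I$ is $H$-linear, and it is injective because $f_m(1)=m$.

If $f\in\mathfrak r(M)^I$, then $f-f_{f(1)}$ vanishes on $I$, so it is zero by Lemma 3. Therefore
$$M\xrightarrow{\ \sim\ }\mathfrak s(M)^I=\mathfrak r(M)^I.$$

Consider the restriction map
$$\operatorname{Hom}_G(\mathfrak s(M),\mathfrak s(M'))\to\operatorname{Hom}_H(M,M').$$
It is injective because $M$ generates $\mathfrak s(M)$, and the functor $\mathfrak s$ provides a section of it. So $\mathfrak s$ is fully faithful. Finally, $\mathfrak s$ preserves surjections because $X\otimes_H-$ does, and injections because $\mathfrak r$ does. ∎

**Proof of Theorem A(3).** By construction $\mathfrak s(M)\subseteq C^\infty(\Gamma\backslash G,M)$. Conversely, let $V\subseteq C^\infty(\Gamma\backslash G,E)$ be generated by $M=V^I$. We first show that $M\to V_\Gamma$ is bijective.

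It is surjective because $X\otimes_HM\to V$ is surjective, and because $(X\otimes_HM)_\Gamma=X_\Gamma\otimes_HM=M$ by Lemma 1.

For injectivity, let $f\in M$ have class zero in $V_\Gamma$. Then so does $Tf$ for every $T\in\mathcal A$. Evaluation at $1$ factors through $V_\Gamma$, so $f(T)=(Tf)(1)=0$. View $f$, a function on $\Gamma\backslash G/I$, as a linear map $X_\Gamma\to E$. It kills the class of every $T\delta$, and these classes exhaust $X_\Gamma$ by Lemma 1. Hence $f=0$.

Let $\mu:V\to V_\Gamma\cong M$ be the resulting map, and consider the $G$-map
$$V\to C^\infty(\Gamma\backslash G,M),\qquad v\mapsto\big(g\mapsto\mu(gv)\big).$$
Its composite with $X\otimes_HM\to V$ is (3.3), so its image is $\mathfrak s(M)$. It is injective, since $\mu(gv)=0$ implies $v(g)=(gv)(1)=0$. Thus $V\cong\mathfrak s(M)$. ∎

**Proof of Theorem A(4).** For each $g$, the map $x\mapsto\lambda(gx)$ belongs to $X^*$. So (3.3) induces a natural surjection $\mathfrak t(M)\to\mathfrak s(M)$.

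Let $M\in\mathcal F_G$. Since (sur) holds, [OS, Thm. 1.9] gives $\mathfrak t(M)^I=M$. The kernel of the surjection therefore has no nonzero $I$-invariants. As $I$ is pro-$p$ and $\operatorname{char}k=p$, the kernel is zero. ∎

The same argument shows that, in characteristic $p$, $\mathfrak s(M)=X\otimes_HM$ whenever $(X\otimes_HM)^I=M$. So $\mathfrak s$ also extends Abe's embedding.

**Proof of Corollary B.** (1) Let $M$ be simple. A nonzero subrepresentation of $\mathfrak s(M)$ has nonzero $I$-invariants. It therefore contains $M$, and so equals $\mathfrak s(M)$. By Lemma 3, $\mathfrak s(M)$ embeds $I$-equivariantly in $C^\infty(I,M)$. Since $\dim M<\infty$, it is admissible. Evaluation at $1$, followed by a nonzero linear form on $M$, is a nonzero $\Gamma$-invariant form.

Conversely, let $V$ be irreducible and smooth, with a nonzero $\Gamma$-invariant form. Then $V$ embeds in $C^\infty(\Gamma\backslash G,k)$ and is generated by $V^I\ne0$. So $V\cong\mathfrak s(V^I)$. A nonzero submodule $M'\subseteq V^I$ gives a nonzero subrepresentation $\mathfrak s(M')\subseteq V$ with invariants $M'$. Hence $M'=V^I$, and $V^I$ is simple.

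(2) Over an algebraically closed field, an irreducible admissible $V$ is supercuspidal if and only if $V^I$ is supersingular [OV, §5]. Simple supersingular modules exist by their classification [O2, V2]. Now apply (1). ∎

## 4. Unramified $p$-adic fields

We now prove Theorem C, with $\pi=p$. Starting from a Hecke eigenvector $v$, we construct a vector $y$ with $(x_{-\theta}(p)-1)y=v$. We then show that $(x_{-\theta}(1)-1)^py=0$. Since $x_{-\theta}(p)=x_{-\theta}(1)^p$, this forces $v=0$.

### 4.1. The module

Let $\theta$ be the highest root of $\Phi_1$, and put $a_0=(-\theta,1)$. Let $H_{\rm aff}\subseteq H$ be the subalgebra generated by the $\tau_a$ and the $\tau_h$, $h\in\mathbf T(\mathbb F_q)$. The algebra $H$ is free as a right $H_{\rm aff}$-module. The assignments
$$\chi(\tau_h)=1,\qquad\chi(\tau_{a_0})=-1,\qquad\chi(\tau_a)=0\quad(a\ne a_0)$$
respect the braid relations and (2.3), so they define a character of $H_{\rm aff}$. Put
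$$M=H\otimes_{H_{\rm aff}}\chi\neq0,\qquad m=1\otimes1.$$

We will show that $\mathfrak t(M)=0$, and that $X\otimes_HM=0$ under the hypotheses of Theorem C(2). The condition $\mathfrak t(M)=0$ says that $\lambda(X)M=0$ for all $\lambda\in X^*$. It therefore suffices to prove both statements after extending $k$, and we assume $\mathbb F_q\subseteq k$.

Let $V$ be either $\mathfrak t(M)$ or, under the hypotheses of Theorem C(2), $X\otimes_HM$. It is generated by the image $v$ of $\delta\otimes m$. We must show that $v=0$.

The vector $v$ is fixed by $\mathcal B$. For $a\ne a_0$, let $P_a=\mathcal B\sqcup\mathcal Bn_a\mathcal B$. Then
$$v=(1+\tau_a)v=\sum_{g\in P_a/\mathcal B}gv$$
is fixed by $P_a$. Hence $v$ is fixed by $K$. Define
$$\xi=\sum_{c\in\mathbb F_q^\times}c^{-1}\,x_\theta(c/p)\in k[G],\qquad y=\xi v.$$

If $\gamma$ is a root orthogonal to the long root $\theta$, the root groups of $\gamma$ and $\theta$ commute. Therefore
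$$x_\gamma(\mathcal O)\text{ fixes }y\text{ whenever }\gamma\perp\theta.\tag{4.1}$$

**Lemma 4.** $(x_{-\theta}(p)-1)y=v$.

*Proof.* For $g\in SL_2(\mathcal O)$, the vector $\varphi_{a_0}(g)v$ depends only on the point $P=g[1:0]\in\mathbb P^1(\mathbb F_q)$. Call it $v_P$. The relation $\tau_{a_0}v=-v$ reads $\sum_{d\in\mathbb F_q}v_{[d:1]}=-v$. Moreover
$$y=\sum_{c\neq0}c^{-1}v_{[1:c]}=\sum_{d\in\mathbb F_q}d\,v_{[d:1]}.$$
The element $x_{-\theta}(p)=x_{a_0}(1)$ sends $v_{[d:1]}$ to $v_{[d+1:1]}$. So it sends $y$ to $y-\sum_dv_{[d:1]}=y+v$. ∎

### 4.2. A degree bound

Let $\alpha$ be a simple root with $n:=\langle\theta,\alpha^\vee\rangle>0$. Since $\Phi_1$ has rank at least two, $\langle\alpha,\theta^\vee\rangle=1$. The extended Dynkin diagrams show that $n=2$ in type $C_r$ and $n=1$ otherwise. Put $u=x_{-\alpha}(1)$.

**Lemma 5.** $(u-1)^{n+1}y=0$.

*Proof when $V=\mathfrak t(M)$.* The set $J=\{a_0,(\alpha,0)\}$ is a proper subset of the affine diagram of $\Phi_1$. It therefore defines a parahoric subgroup $P_J$. Let $H_J\subset H_{\rm aff}$ be the subalgebra of functions supported on $P_J$. By [OS, Prop. 1.4], $H$ is free as a right $H_J$-module.

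We construct a nonzero $\varepsilon\in H_J$ such that
$$h\varepsilon=\chi(h)\varepsilon\quad(h\in H_J),\qquad(u-1)^{n+1}\xi\,\varepsilon=0\ \text{ in }X.\tag{4.2}$$

Let $\mathbf L$ be the simply connected cover of the derived group of the reductive quotient of $P_J$. It is $SL_3$ or $Sp_4$ over $\mathbb F_q$, with simple roots $\alpha_0=-\theta$ and $\alpha$. The set $P_J/\mathcal B$ is the set of $\mathbb F_q$-points of its flag variety. The groups $\varphi_a(SL_2(\mathcal O))$, $a\in J$, act on this set through the corresponding subgroups of $\mathbf L(\mathbb F_q)$. The $\mathcal B$-orbits are the Bruhat cells.

Let $E$ be the irreducible algebraic representation of $\mathbf L$ over $k$ whose highest weight $\omega$ satisfies $\langle\omega,\alpha_0^\vee\rangle=1$ and $\langle\omega,\alpha^\vee\rangle=0$. Choose $\mathbb F_q$-rational highest weight vectors $e\in E$ and $\eta\in E^\vee$. Write $\bar x_\gamma$ for the root homomorphisms of $\mathbf L$. The groups $\bar x_{\pm\alpha}$ fix $e$, and
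$$\bar x_{-\alpha_0}(c)e=e+ce'$$
with $e'$ of weight $\omega-\alpha_0$.

The vector $\bar x_{-\alpha}(j)e'$ is a polynomial in $j$ of degree at most $n$. Indeed, $s_\alpha$ sends $\omega-\alpha_0-i\alpha$ to $\omega-\alpha_0+(i-n)\alpha$, which is not a weight of $E$ when $i>n$.

The vector $\eta^{\otimes(q-1)}$ is fixed by the Borel subgroup of $\mathbf L(\mathbb F_q)$. So we have an $\mathbf L(\mathbb F_q)$-equivariant map
$$\Psi:E^{\otimes(q-1)}\to k[P_J/\mathcal B]\subset X,\qquad \Psi(\zeta)(g)=\langle\eta^{\otimes(q-1)},g^{-1}\zeta\rangle,$$
where the inclusion in $X$ is by pullback of functions. Put $\varepsilon=\Psi(e^{\otimes(q-1)})$. This function is constant on Bruhat cells and nonzero on the big cell. Hence $0\neq\varepsilon\in H_J$, and $\tau_h\varepsilon=\varepsilon$ for $h\in\mathbf T(\mathbb F_q)$.

Since $\bar x_{\pm\alpha}$ fix $e$, we have $\tau_{(\alpha,0)}\varepsilon=q\varepsilon=0$. Also
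$$\big((1+\tau_{a_0})\varepsilon\big)(g)=\sum_{[c:d]\in\mathbb P^1(\mathbb F_q)}\langle\eta,g^{-1}(ce+de')\rangle^{q-1}=0,$$
because a linear form on $\mathbb F_q^2$ is nonzero at either $0$ or $q$ points of $\mathbb P^1(\mathbb F_q)$. This proves the first part of (4.2).

Let $D:E\to E^{\otimes(q-1)}$ be the linear map
$$D(e'')=\sum_{i=0}^{q-2}e^{\otimes i}\otimes e''\otimes e^{\otimes(q-2-i)}.$$
For $0\le i\le q-1$, the sum $\sum_{c\ne0}c^{i-1}$ is $-1$ if $i=1$ and $0$ otherwise. Hence
$$\sum_{c\ne0}c^{-1}(e+ce')^{\otimes(q-1)}=-D(e').$$
It follows that $u^j\xi\varepsilon=-\Psi D(\bar x_{-\alpha}(j)e')$ for $j\in\mathbb Z$. This is a polynomial in $j$ of degree at most $n$, so its $(n+1)$-st finite difference vanishes. This proves (4.2).

Now put $x=(u-1)^{n+1}\xi\delta\in X$. By (4.2), $x\varepsilon=0$. For any $\lambda\in X^*$ we get $\lambda(x)\varepsilon=0$. Write $\lambda(x)=\sum_id_ih_i$, where $(d_i)$ is a basis of $H$ over $H_J$ and $h_i\in H_J$. Then $h_i\varepsilon=0$, so $\chi(h_i)=0$ for all $i$. Hence $\lambda(x)m=0$.

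This holds for all $\lambda$, so the image of $x\otimes m$ in $\mathfrak t(M)$ is zero. That image is $(u-1)^{n+1}y$. ∎

*Proof when $V=X\otimes_HM$, $F=\mathbb Q_p$ and $n=1$.* Put $\beta=\theta-\alpha$. The long roots $\alpha,\beta$ generate a subsystem of type $A_2$. The abelian group $x_\theta(p^{-1}\mathbb Z_p)\,x_\beta(p^{-1}\mathbb Z_p)$ acts on the span of its translates of $v$ through its quotient $A=\mathbb F_p^2$. Let $g_1=x_\theta(1/p)$ and $g_2=x_\beta(1/p)$.

In the notation of Lemma 4, the sum of all the $v_P$ is zero. Therefore
$$(g_1-1)^{p-1}v=\sum_{c\in\mathbb F_p}v_{[1:c]}=-n_{a_0}v.$$
This vector is fixed by $g_1$. It is also fixed by $g_2$, because $n_{a_0}^{-1}g_2n_{a_0}=x_{-\alpha}(\pm1)\in K$. The element $u$ fixes $v$, normalizes $A$, and conjugates $g_1$ to $g_1g_2^{\pm1}$ while commuting with $g_2$. Hence
$$(g_i-1)(g_1g_2^j-1)^{p-1}v=0\qquad(i=1,2;\ j\in\mathbb F_p).$$

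Let $\mathfrak m$ be the maximal ideal of $k[[Y_1,Y_2]]$, where $Y_i$ acts as $g_i-1$. The displayed operators have leading forms $Y_i(Y_1+jY_2)^{p-1}$. By the Vandermonde determinant these span all forms of degree $p$. Nakayama's lemma gives $\mathfrak m^pv=0$.

By the binomial expansion, $\psi(c,d)=g_1^cg_2^dv$ is therefore a polynomial on $\mathbb F_p^2$ of total degree at most $p-1$. Let $\psi_1$ be its homogeneous part of degree one. Then
$$u^jy=\sum_{c\ne0}c^{-1}\psi(c,\pm jc)=-\psi_1(1,\pm j).$$
This has degree at most one in $j$, so $(u-1)^2y=0$. ∎

### 4.3. Conclusion

Put $y_j=u^jy$ for $0\le j\le4$. By Lemma 5, $y_j$ is a polynomial in $j$ of degree at most $n$. Since $p\geq5$, Lagrange interpolation gives:

**(4.3)** The vector $y$ is a linear combination of any $n+1$ of the vectors $y_0,\dots,y_4$.

**Lemma 6.** $(x_{-\theta}(1)-1)^4y=0$.

*Proof for $n=1$.* Put $\beta=\theta-\alpha$ and $b=x_{-\beta}(1)$. We first show that
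$$(b-1)^2y=0.\tag{4.4}$$

Let $W_\theta$ be the group generated by the simple reflections that fix $\theta$. Choose $\beta'$ of minimal height in $W_\theta\beta$. It is a long root with $\langle\beta',\theta^\vee\rangle=1$. Hence
$$\beta'=\alpha'+\sum_\gamma c_\gamma\gamma,$$
where $\alpha'$ is simple, the $\gamma$ are simple roots orthogonal to $\theta$, and $c_\gamma\ge0$. Minimality gives $(\beta',\gamma)\le0$ for these $\gamma$, so $(\beta',\beta')\le(\beta',\alpha')$. As $\beta'$ is long, the Cauchy–Schwarz inequality forces $\beta'=\alpha'$.

Lemma 5 applies to $\alpha'$ with $n=1$. By (4.1), the elements of $W_\theta$ have representatives in $K$, products of elements $x_{\pm\gamma}(\pm1)$, that fix $y$. Conjugating by one of them proves (4.4).

The Chevalley commutator formula gives
$$b_j:=u^jbu^{-j}=bz^j,\qquad z=x_{-\theta}(\pm1),$$
and $b,z$ commute. By (4.4), $(b_j-1)^2y_j=0$. Then (4.3) gives
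$$(b_i-1)^2(b_j-1)^2y=0\qquad(0\le i<j\le4).$$

Since $V$ is smooth, $k[[B,Z]]$ acts on it by $B=b-1$ and $Z=z-1$. The displayed operators have leading forms $l_i^2l_j^2$, where $l_j=B+jZ$. Any three of the $l_j^2$ span the quadratic forms. So the span of the $l_i^2l_j^2$ with $i\neq j$ contains $l_i^2Q$ for every $i$ and every quadratic form $Q$. It therefore contains all quartic forms. Nakayama's lemma gives $(B,Z)^4y=0$, and in particular $(z-1)^4y=0$.

*Proof for $n=2$.* Now $\beta=\theta-2\alpha$ is a long root orthogonal to $\theta$. By (4.1), $b=x_{-\beta}(1)$ fixes $y$. The commutator formula in type $C_2$ gives
$$b_j:=u^jbu^{-j}=b\,d^{\,j}z^{j^2},\qquad d=x_{-\alpha-\beta}(\pm1),\quad z=x_{-\theta}(\pm1),$$
and $b,d,z$ commute. Since $b_j$ fixes $y_j$, (4.3) gives
$$(b_{j_1}-1)(b_{j_2}-1)(b_{j_3}-1)y=0\qquad(0\le j_1<j_2<j_3\le4).$$

Let $k[[B,Y,Z]]$ act by $B=b-1$, $Y=d-1$ and $Z=z-1$. The ten displayed operators have leading forms $l_{j_1}l_{j_2}l_{j_3}$, where $l_j=B+jY+j^2Z$. Any three of the $l_j$ are linearly independent. So at the point $l_i=l_j=0$ of $\mathbb P^2$, the only one of the ten products that does not vanish is the one omitting $l_i$ and $l_j$.

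The ten products are therefore linearly independent, and they span the ten-dimensional space of cubic forms. Nakayama's lemma gives $(z-1)^3y=0$. ∎

**Proof of Theorem C.** By Lemmas 4 and 6, and since $\operatorname{char}k=p\ge5$,
$$v=(x_{-\theta}(p)-1)y=(x_{-\theta}(1)-1)^py=0.$$
Hence $V=0$.

Let $N$ be a simple quotient of the nonzero cyclic module $M$. Both $\mathfrak t$ and $X\otimes_H-$ preserve surjections. So $\mathfrak t(N)=0$, and $X\otimes_HN=0$ in case (2).

If (sur) held, there would be $\lambda\in X^*$ with $\lambda(\delta)=1$. Then $N\to\mathfrak t(N)$ would be injective, a contradiction. Finally, in case (2),
$$\operatorname{Hom}_H(N,V'^I)=\operatorname{Hom}_G(X\otimes_HN,V')=0$$
for every smooth representation $V'$. ∎

## References

* [A] N. Abe, *A comparison between pro-p Iwahori–Hecke modules and mod p representations*, Algebra Number Theory 13 (2019); arXiv:1807.03519.
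* [BK] A. Braverman, D. Kazhdan, *Hecke algebras for the 1st congruence subgroup and bundles on ℙ¹ I: the case of finite field*, arXiv:2312.07138.
* [Ca] M. Cabanes, *A criterion of complete reducibility and some applications*, Astérisque 181–182 (1990).
* [CE] M. Cabanes, M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge Univ. Press, 2004.
* [DK] N. Dupré, J. Kohlhaase, *Model categories and pro-p Iwahori–Hecke modules*, arXiv:2112.03150.
* [HKV] F. Herzig, K. Kozioł, M.-F. Vignéras, *On the existence of admissible supersingular representations of p-adic reductive groups*, arXiv:1905.00053.
* [HNY] J. Heinloth, B.-C. Ngô, Z. Yun, *Kloosterman sheaves for reductive groups*, Ann. of Math. 177 (2013); arXiv:1005.2765.
* [Ko] J. Kohlhaase, *Coefficient systems on the Bruhat–Tits building and pro-p Iwahori–Hecke modules*, arXiv:1802.10502.
* [Kz1] K. Kozioł, *Pro-p-Iwahori invariants for SL₂ and L-packets of Hecke modules*, arXiv:1308.6239.
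* [Kz2] K. Kozioł, *Non-equivalence of pro-p-Iwahori invariants*, arXiv:2608.19570.
* [O1] R. Ollivier, *Le foncteur des invariants sous l'action du pro-p-Iwahori de GL₂(F)*, J. reine angew. Math. 635 (2009).
* [O2] R. Ollivier, *Compatibility between Satake and Bernstein-type isomorphisms in characteristic p*, arXiv:1211.5366.
* [OS] R. Ollivier, P. Schneider, *A canonical torsion theory for pro-p Iwahori–Hecke modules*, Adv. Math. 327 (2018); arXiv:1602.00738 (numbering as on arXiv).
* [OV] R. Ollivier, M.-F. Vignéras, *Parabolic induction in characteristic p*, Selecta Math. 24 (2018); arXiv:1703.04921.
* [V1] M.-F. Vignéras, *Pro-p-Iwahori Hecke ring and supersingular $\overline{\mathbb F}_p$-representations*, Math. Ann. 331 (2005).
* [V2] M.-F. Vignéras, *The pro-p Iwahori Hecke algebra of a reductive p-adic group III*, J. Inst. Math. Jussieu 16 (2017).
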